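\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\phi{\varphi}
\def\R{{\mathbb R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Multimodal inverse limit spaces]{On the classification of multimodal inverse limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37B45, 37E05, 54F15}
\keywords{inverse limit space, multimodal map, Ingram Conjecture, rigidity}

\begin{abstract}
We prove that if $f$ and $g$ are mixing piecewise monotone interval maps and $f$ has an asymmetric periodic point, then their inverse limit spaces are homeomorphic if and only if $f^a=\beta\circ\alpha$ and $g^b=\alpha\circ\beta$ for some $a,b\ge 1$ and interval maps $\alpha,\beta$. No assumption is made on the recurrence of the turning points. A random map of constant slope satisfies the hypothesis with probability tending to $1$ as the number of laps grows.
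\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A central problem on inverse limit spaces is to decide how much of the bonding map can be recovered from the topology of the space. For the tent maps of $[0,1]$, Ingram's Conjecture asserts that the space determines the slope $s\in[1,2]$. After work on finite \cite{Kai,St} and non-recurrent \cite{RS} critical orbits, it was proved by Barge, Bruin and \v{S}timac \cite{BBS}, and Bruin and \v{S}timac \cite{BS1} went on to study the self-homeomorphisms of these spaces up to isotopy.

The proof in \cite{BBS} uses that there is only one turning point. It also uses a ray which lies outside the core of the space, and which homeomorphisms have to preserve. The inverse limit of a mixing map is indecomposable and has no such ray. For the cores of tent maps, the conjecture has been established when the critical orbit is finite \cite{Kai,St}, non-recurrent \cite{ABC} or Fibonacci-like \cite{BS2}. These cases form a null set of slopes, since the critical orbit is almost always dense \cite{BM}. For maps with several turning points, the classification results that we know of concern Markov maps \cite{BD,BJV}.

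In this paper we classify the inverse limit spaces of a large class of mixing multimodal maps, with no condition on recurrence. We write $K_f$ for the inverse limit space of $f$ and $\sigma_f$ for its shift homeomorphism. Two interval maps $f$ and $g$ are {\em commensurable} if there are integers $a,b\ge 1$ and continuous maps $\alpha,\beta$ between their intervals such that
\[
f^a=\beta\circ\alpha \qquad\text{and}\qquad g^b=\alpha\circ\beta .
\]
This is Williams' shift equivalence \cite{Wi}, up to iterates. It implies that $K_f$ and $K_g$ are homeomorphic, that $\sigma_f^a$ and $\sigma_g^b$ are conjugate, and that $a\,h_{top}(f)=b\,h_{top}(g)$. We call a topologically mixing piecewise monotone map $f$ {\em rigid} if, conversely, every mixing piecewise monotone map $g$ with $K_g$ homeomorphic to $K_f$ is commensurable with $f$.

An interval $J$ is {\em symmetric} if $f^n\circ\rho=f^n$ on $J$ for some $n$ and some decreasing homeomorphism $\rho:J\to J$. A point $p$ is {\em asymmetric} if it has a one-sided neighborhood which contains no symmetric interval with endpoint $p$. Our main result is:

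\begin{theorem}\label{thm:main}
Every mixing piecewise monotone interval map with an asymmetric periodic point is rigid.
\end{theorem}

Nothing further is asked of the second map $g$, and it may have a different number of laps. The hypothesis on $f$ can often be seen on its graph. We say that $f$ has {\em no critical relations} if the points $f^n(c)$, for $n\ge0$ and $c$ a turning point, are pairwise distinct.

\begin{theorem}\label{thm:criterion}
Let $f$ be a mixing piecewise monotone map with no critical relations, and let $p$ be a fixed point in the interior of a lap $L$. If $p\notin f(L')$ for each lap $L'$ adjacent to $L$, then $p$ is asymmetric. If $f$ increases on $L$, then one such lap $L'$ suffices.
\end{theorem}

Given reals $v=(v_0,\dots,v_N)$, let $f_v$ be the self-map of $[\min v_i,\max v_i]$ which runs through the values $v_0,\dots,v_N$ at constant speed. Every continuous surjection with finitely many laps and slope $\pm s$ has this form.

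\begin{corollary}\label{cor:typical}
(1) For Lebesgue almost every $v$ near $(0,1,\frac45,1,0)$ with $v_4<v_0$, the map $f_v$ is mixing and rigid.

(2) If $v_0,\dots,v_N$ are independent and uniformly distributed in $[0,1]$, then $f_v$ is mixing and rigid with probability tending to $1$ as $N\to\infty$.
\end{corollary}

Some hypothesis is needed in Theorem~\ref{thm:main}. A {\em Knaster continuum} is the inverse limit of an open non-injective map of an arc. The open maps of constant slope with $6$ and $12$ laps give homeomorphic Knaster continua \cite{Wa}, although $\log 6/\log 12$ is irrational. In the absence of recurrence, our method shows that there are no other exceptions.

\begin{theorem}\label{thm:nonrec}
Let $f$ be a mixing piecewise monotone map whose turning points are all periodic or non-recurrent. Then $f$ is rigid, or $K_f$ is a Knaster continuum.
\end{theorem}

We make no claim about maps which have a non-periodic recurrent turning point and no asymmetric periodic point. In particular, we do not settle the remaining cases for cores of tent maps.

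The idea of following symmetric arcs under a homeomorphism comes from \cite{BBS}. Our Proposition~\ref{prop:recog}, which says that limits of approximate symmetries are exact, has a unimodal precursor for reflections in \cite[Proposition 3.6]{BBS}, and it plays the role of Moss\'e's recognizability theorem for substitutions \cite{Mo}. Replacing a homeomorphism by an affine map is familiar from the rigidity of substitution tiling spaces \cite{BaS,Kw}. The difficulty here is that recurrence creates arbitrarily small folds, so a long straight arc might be mapped to an arc which is folded everywhere. We deal with the small folds by an averaging argument (Lemma~\ref{lem:good}), and we show that an arc starting at an asymmetric point cannot be folded up in this way. The proofs do not rely on the results of \cite{BBS,BS1}.

Section~\ref{sec:tent} contains the definitions, the facts on exact symmetries, and the proofs of Theorem~\ref{thm:criterion} and Corollary~\ref{cor:typical}. Section~\ref{sec:approx} treats approximate symmetries. In Section~\ref{sec:homeo} we apply these results to homeomorphisms and prove Theorems~\ref{thm:main} and~\ref{thm:nonrec}.

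\section{Multimodal tent maps and their symmetries}\label{sec:tent}

Intervals are compact and non-degenerate unless written with round brackets, and $|J|$ is the length of $J$. A continuous map is {\em piecewise monotone} if its domain is a finite union of maximal intervals of strict monotonicity, called {\em laps}. A mixing piecewise monotone map is {\em locally eventually onto}: every interval is mapped onto the whole domain by some iterate, see \cite{Ru}. By \cite{Pa} it is conjugate to a map of constant absolute slope. The notions in the introduction are invariant under conjugacy. So from now on $f$ and $g$ are locally eventually onto maps of $I=[0,1]$ with slopes $\pm s$ and $\pm t$, where $s,t>1$. Note that a single iterate maps all intervals of a given length onto $I$.

We have
\[
K_f=\{x=(\dots,x_{-2},x_{-1},x_0): f(x_{-k-1})=x_{-k}\in I \text{ for all } k\ge0\},
\]
with projections $\pi_k(x)=x_{-k}$, metric $d(x,y)=\sum_{k\ge0}2^{-k}|x_{-k}-y_{-k}|$, and shift $\sigma_f(x)=(\dots,x_{-1},x_0,f(x_0))$.

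Let $C_f\subset(0,1)$ be the set of turning points. A point $x$ is {\em precritical} if $f^n(x)\in C_f$ for some $n\ge0$, and {\em postcritical} if $x\in f^n(C_f)$ for some $n\ge1$. A point $x\in(0,1)$ is a turning point of $f^n$ if and only if $f^j(x)\in C_f$ for some $j<n$. In that case $x$ is the midpoint of a symmetric interval. Precritical points are dense.

\begin{lemma}\label{lem:laps}
\begin{enumerate}
\item There are $\Lambda\ge1$ and $\lambda<s$ such that $f^n|_J$ has at most $\Lambda(s^n|J|+\lambda^n)$ laps, for all $J$ and $n\ge0$.
\item For every $\eta>0$ there is $\kappa\in(0,1)$ such that $|f^n(J)|\le\kappa$ implies $|f^j(J)|<\eta$ for all $j\le n$.
\item If each $f^j(J)$, $j<n$, contains at most one turning point of $f$, then some lap of $f^n|_J$ is mapped onto $f^n(J)$.
\item If $f^n(J)=I$, then the interiors, relative to $I$, of the images of the laps of $f^n|_J$ cover $I$.
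\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $b$ with $s^b>2$, and let $d_b$ be the length of the shortest lap of $f^b$. The number $\ell_k$ of laps of $f^{bk}|_J$ satisfies $\ell_{k+1}\le 2\ell_k+s^{bk}|J|/d_b$. This gives the bound with $\lambda=2^{1/b}$, since the number of laps is non-decreasing in $n$.

(2) Some $f^N$ maps all intervals of length at least $\eta$ onto $I$. If $f$ has $\ell$ laps, then each iteration divides lengths by at most $\ell$. So any $\kappa<\min\{1,\eta\ell^{-N}\}$ works.

(3) If $f$ has two laps on an interval, then the longer one covers the image. Use induction on $n$.

(4) The images of consecutive laps overlap in an interval. If $y\in(0,1)$ were interior to no image, then all images would lie on the same side of $y$. The points $0$ and $1$ are relatively interior to any image containing them.
\end{proof}

Put $\delta=1/(16\Lambda)$, and call a lap of $f^n|_J$ {\em long} if its image has length at least $4\delta$. If $\lambda^n\le s^n|J|$, then
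\begin{equation}\label{eq:long}
f^n|_J \text{ has at most } 2\Lambda s^n|J| \text{ laps, and at least } \tfrac12 s^n|J| \text{ long laps.}
\end{equation}
Indeed, the other laps account for at most half of the total variation $s^n|J|$.

The next lemma says that, however recurrent the orbit of a point $x$ may be, most annuli around $x$ grow to a definite size without being folded.

\begin{lemma}\label{lem:good}
For every $\theta\in(0,\frac12)$ there are $\delta_\theta\in(0,1)$ and $N_\theta$ with the following property. If $[x-y,x+y]\subset I$, call $y>0$ {\em $\theta$-good at $x$} if $f^k$ is monotone on each of the two intervals $x\pm[\theta y,(1-\theta)y]$ whenever $s^ky\le\delta_\theta$, and {\em $\theta$-bad} otherwise. Then for all $x\in I$ and $N\ge N_\theta$, the set of $u\in[0,N]$ for which $s^{-u}$ is $\theta$-bad at $x$ has measure at most $N/10$.
\end{lemma}

\begin{proof}
Take an integer $N_\theta=b\ge 40/(\theta\log s)$. Put $F=f^b$, and let $\delta_\theta$ be less than half the length of the shortest lap of $F$. Define
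\[
\xi_j=s^{-bj}\dist(F^j(x),C_F),\qquad U(y)=\frac1y\sum_{0\le j<N/b,\ \xi_j<y}\xi_j .
\]
Each $j$ contributes at most $1/\log s$ to $\int_0^N U(s^{-u})\,du$. So the set of $u\in[0,N]$ with $2U(s^{-u})>\theta$ has measure at most $2(N/b+1)/(\theta\log s)\le N/10$.

Suppose that $y\ge s^{-N}$, $[x-y,x+y]\subset I$ and $2U(y)\le\theta$. For $z=x\pm y$, the numbers $r_k=s^{-k}|f^k(z)-f^k(x)|$ are non-increasing, and $r_0=y$. Let $s^{bj}y\le\delta_\theta$, so that $j<N/b$. Then $r_{b(j+1)}=r_{bj}$, unless a turning point of $F$ lies strictly between $F^j(x)$ and $F^j(z)$. In that case it is the only one, and it is the one nearest to $F^j(x)$. Hence $\xi_j<y$ and $r_{b(j+1)}\ge r_{bj}-2\xi_j$.

It follows that $r_k\ge(1-\theta)y$ whenever $s^ky\le\delta_\theta$. By Lemma~\ref{lem:laps}(3), $f^k$ has a lap of length at least $(1-\theta)y$ between $x$ and $z$. So $y$ is $\theta$-good.
\end{proof}

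\begin{defi}\label{df:symmetry}
A {\em symmetry} of $f$ is an isometry $\rho:J\to I$, defined on an interval $J\subset I$, such that $f^n\circ\rho=f^n$ on $J$ for some $n$. The map $f$ is {\em exceptional} if there is an interval on which arbitrarily small non-zero translations are symmetries.

Let $\psi:J\to I$ be continuous and injective, and let $k\ge0$. If $f^k$ is monotone on an interval $L\subset J$ and on $\psi(L)$, then $f^k\circ\psi\circ(f^k|_L)^{-1}$ is the {\em $k$-piece of $\psi$ carried by $L$}. Its {\em length} is $|f^k(L)|$.
\end{defi}

A homeomorphism $\rho$ between intervals with $f^n\circ\rho=f^n$ is an isometry, as one sees by comparing total variations. So an interval is symmetric if and only if the reflection in its midpoint is a symmetry. Symmetries can be restricted, inverted and composed, and an isometry which is a symmetry near every point of its domain is a symmetry. Pieces of pieces are pieces. The piece carried by $L$ is a symmetry if and only if $\psi|_L$ is.

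\begin{lemma}\label{lem:exceptional}
(1) If $f$ is not exceptional, then for every $\ell>0$ only finitely many isometries of $\R$ restrict to a symmetry on some interval of length $\ell$.

(2) If $f$ is exceptional, then there are arbitrarily small $v>0$ for which $x\mapsto x+v$ is a symmetry on $[0,1-v]$. Moreover, $f$ has no asymmetric point and $K_f$ is a Knaster continuum.
\end{lemma}

\begin{proof}
(1) Otherwise there is a convergent sequence of distinct symmetries $\rho_i$ on one interval. On its middle half, the $\rho_{i+1}^{-1}\circ\rho_i$ are arbitrarily small non-zero translations.

(2) Let $J$ be the interval in Definition~\ref{df:symmetry}, and let $f^N(J)=I$. By Lemma~\ref{lem:laps}(4), any two sufficiently close points of $I$ lie in the image of one lap of $f^N|_J$. So if a small translation by $\pm s^{-N}v$ is a symmetry on $J$, then there is $n\ge1$ with $f^n(x+v)=f^n(x)$ on $[0,1-v]$.

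Take such a $v$ with $2v$ less than the length of each lap of $f$, and extend $f^n$ to a $v$-periodic function $W$ on $\R$. Let $A:\R\to\R$ be the affine map which agrees with $f$ on a given lap. On this lap $f\circ W=W\circ A$. The right side has period $v/s$. The left side has period $v$ on $\R$ and period $v/s$ on the lap, so it has period $v/s$ on $\R$. Hence $f\circ W=W\circ A$ on $\R$.

Let $G$ be the discrete group of isometries of $\R$ which preserve $W$. The last identity gives $AGA^{-1}\subset G$, and $A'A^{-1}\in G$ for any two branches $A,A'$. Thus $G$ contains reflections, and their centers are spaced at most $v/2$ apart. As $v$ can be arbitrarily small, no point is asymmetric. Also, $\R/G$ is an arc, on which all branches induce the same open map $T$ of slope $\pm s$. If $q:I\to\R/G$ is the projection and $\overline W:\R/G\to I$ is induced by $W$, then $f^n=\overline W\circ q$ and $T^n=q\circ\overline W$. So $K_f$ is homeomorphic to $K_T$.
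\end{proof}

We next look at the places where a symmetry ends. For an isometry $\rho:J\to I$, let $Z_k$ be the union of the intervals on which $f^k\circ\rho=f^k$. This is a finite union of intervals, and it increases with $k$. A boundary point $u$ of $Z_k$ in the interior of $J$ is a {\em cusp at time $k$}, with {\em value} $m=f^k(u)=f^k(\rho(u))$. Exactly one of $f^k$ and $f^k\circ\rho$ turns at $u$, so $m$ is postcritical. On the side of $u$ away from $Z_k$ we have
\begin{equation}\label{eq:mirror}
f^k\circ\rho=2m-f^k \quad\text{near } u.
\end{equation}
If $m$ is precritical, then $u$ is interior to $Z_j$ for large $j$. If it is not, then $u$ is a cusp at all later times.

\begin{lemma}\label{lem:ends}
Let $\rho:[x',x]\to I$ be an isometry which is a symmetry on $[x',x'']$ for all $x''\in(x',x)$, but not on $[x',x]$. Then there is $r>0$ such that, for all large $k$, the maps $f^k$ and $f^k\circ\rho$ agree on no subinterval of $[x-rs^{-k},x]$, and each has at most one turning point in $(x-rs^{-k},x)$.
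\end{lemma}

\begin{proof}
The set $P$ of points which are both precritical and postcritical is finite, because an orbit which meets $C_f$ infinitely often is finite. We have $x\notin Z_k$ for all $k$. For large $k$, the point $u_k=\max Z_k$ is a cusp. It is interior to a later $Z_j$, so its value lies in $P$.

We claim that $s^k(x-u_k)$ is bounded below. The value of $u_k$ is mapped to some $c\in C_f$ by $f^i$, with $i$ bounded independently of $k$. Put $j=k+i+1$. If $s^k(x-u_k)$ is small enough, then $f^j$ and $f^j\circ\rho$ both map $[u_k,x]$ into a one-sided neighborhood of $f(c)$ which meets $P$ at most in $f(c)$. So the cusp $u_j\in[u_k,x)$ has value $f(c)$. By \eqref{eq:mirror}, the two maps then take values on opposite sides of $f(c)$. This contradiction proves the claim.

It now suffices to show that the turning values of $f^k$ on $(u_k,x)$ lie in a finite set independent of $k$. The same argument applies to $f^k\circ\rho$, and then consecutive turning points of either map are at least a constant times $s^{-k}$ apart.

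Let $\zeta\in(u_k,x)$ and $f^j(\zeta)=c\in C_f$ with $j<k$. We may assume that $c$ has an infinite orbit, and we have to bound $k-j$. For large $N$ we have $f^N\circ\rho=f^N$ near $\zeta$. So $f^{j'}(\rho(\zeta))=c'\in C_f$ for some $j'<N$, and $f^{N-j}(c)=f^{N-j'}(c')$. Since the orbit of $c$ is infinite, the pair $(c,c')$ determines $j-j'$. There are finitely many pairs. Hence there is $a$, depending only on $f$, such that $f^{j+a}(\zeta)=f^{j+a}(\rho(\zeta))$ and this point is not precritical. Every iterate of $f$ is injective near that point, so $f^{j+a}\circ\rho=f^{j+a}$ near $\zeta$. As $\zeta\notin Z_k$, we get $k-j<a$.
\end{proof}

We close this section with the results on the existence of asymmetric points.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that $J$ is a symmetric interval with endpoint $p$. If $f$ increases on $L$, take $J$ on the side of the given lap $L'$. Let $k$ be minimal such that $J'=f^k(J)$ has a turning point in its interior. Then $J'$ is symmetric with endpoint $p$, and in the increasing case it is on the same side of $p$ as $J$.

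Let $c\in C_f\cap\Int J'$, and let $c^*$ be its mirror image in $J'$. For large $n$, the point $c^*$ is a turning point of $f^n$ and $f^n(c^*)=f^n(c)$. As there are no critical relations, $c^*=c$. So the midpoint of $J'$ is the only turning point in $\Int J'$. Therefore the other endpoint of $J'$ lies in the adjacent lap $L'$ and is mapped to $f(p)=p$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:typical}, given Theorem~\ref{thm:main}]
We first show that $f_v$ has no critical relations if the $v_i$ are algebraically independent, which is true almost everywhere. Delete the $v_i$, $0<i<N$, which are not local extrema, so that $f_v$ has $d$ laps and values $v_0,\dots,v_d$. Write its branches as $\pm sx+b_i$, $1\le i\le d$. Then $v_i=(b_i+b_{i+1})/2$ for $0<i<d$. The equations $v_0=f_v(\min v_i)$ and $v_d=f_v(\max v_i)$ show, since $s>1$, that $v_0$ and $v_d$ also belong to $\mathbb Q(s,b_1,\dots,b_d)$. So $s,b_1,\dots,b_d$ are algebraically independent. For $n\ge1$, the $n$-th image of the $i$-th turning point is a polynomial in $s$ with leading term $\pm s^{n-1}(b_i+b_{i+1})/2$. This term determines $n$ and $i$, so there are no critical relations.

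(1) Here $s$ is close to $\frac{12}5>2$. An interval with at most one turning point in its interior is expanded by a factor at least $s/2$, so some image of any interval contains one of the two middle laps. The next three images of such a lap are close to $[\frac45,1]$, $[0,\frac{12}{25}]$ and $[0,1]$. The fourth contains all turning points and the right endpoint. As $v_4=\min v_i$, the fifth is the whole interval. So $f_v$ is mixing. The last lap has a fixed point close to $\frac{12}{17}<\frac45$, to which Theorem~\ref{thm:criterion} applies.

(2) We return to the full list $v_0,\dots,v_N$. Let $x_0<\dots<x_N$ be the successive points at which $f_v$ takes these values, so $x_i-x_0=s^{-1}\sum_{1\le j\le i}|v_j-v_{j-1}|$. Put $\eps=N^{-1/4}$ and $M=\lceil\sqrt N\rceil$. With probability tending to $1$:
\begin{itemize}
\item $s\ge N/4$, and $|x_i-i/N|\le\eps$ for all $i$ (apply Hoeffding's inequality to the even and the odd terms of the sum);
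\item any $M$ consecutive $v_i$ include one below $\eps$ and one above $1-\eps$;
\item the largest and the smallest $v_i$ have $i/N\in[2\eps,1-2\eps]$;
\item some $i\in[0.4N,0.6N]$ has $v_{i-1}<\frac14$ and $\frac34<v_{i+1}<\min\{v_i,v_{i+2}\}$.
\end{itemize}
An interval containing fewer than $M$ of the $x_i$ is expanded by a factor at least $s/M>1$. The image of any other interval contains $[\eps,1-\eps]$, so its second image is everything. Thus $f_v$ is mixing. By the last item, $f_v$ increases on $[x_{i-1},x_i]\subset(\frac14,\frac34)$, has a fixed point there, and exceeds $\frac34$ on the next lap. So Theorem~\ref{thm:criterion} applies.
\end{proof}

\section{Approximate symmetries}\label{sec:approx}

In this section $f$ is not exceptional. Distances between maps are uniform distances.

Let $\psi:J\to I$ be continuous and injective, with $|f^n\circ\psi-f^n|\le\eps$. On each interval $L\subset J$ where $f^n$ is monotone, we have $s^n|\psi(L)|\ge s^n|L|-2\eps$. The map $f^n$ has at most $2\Lambda s^n$ laps. Summing over laps, and doing the same for $\psi^{-1}$, we find that $\psi$ changes the length of each interval by at most $4\Lambda\eps$. For $k\le n$, a $k$-piece of $\psi$ satisfies the same hypothesis with $n-k$ in place of $n$. Hence
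\begin{equation}\label{eq:isom}
s^k\big||\psi(L)|-|L|\big|\le4\Lambda\eps\qquad\text{if $L$ carries a $k$-piece of $\psi$, $0\le k\le n$.}
\end{equation}

\begin{defi}\label{df:matching}
A {\em matching sequence} on $J$ consists of integers $n_i\ge0$ and uniformly convergent continuous injections $\psi_i:J\to I$ such that
\[
\eps_i:=\sup_J|f^{n_i}\circ\psi_i-f^{n_i}|\to0 .
\]
\end{defi}

By \eqref{eq:isom}, the limit is an isometry, and the condition $\eps_i\to0$ alone gives convergence along a subsequence. If $n_i\not\to\infty$, the limit is clearly a symmetry. The domain of $\psi_i$ may be allowed to fall short of $J$ by $o(s^{-n_i})$, because we can precompose with an affine map which moves points by that amount.

Our aim is to show that the limit is always a symmetry. By Lemma~\ref{lem:exceptional}(1), there is $\nu_0\in(0,\delta/2)$ such that, on intervals of length $\delta$, the identity is the only symmetry within $2\nu_0$ of the identity. Call a translation {\em moderate} if its size lies in $[\nu_0/s,\nu_0]$. On an interval of length $\delta$, a moderate translation is at distance at least $\nu_0/s$ from every symmetry.

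\begin{lemma}\label{lem:amplify}
For every $\ell\in(0,1)$ there is $\nu(\ell)>0$ with the following property. Let $\rho$ be an isometry and $\tau\ne\rho$ a symmetry on an interval of length at least $\ell$, with $|\rho-\tau|\le\nu(\ell)$. Then for some $k\ge1$, $\rho$ has a $k$-piece of length at least $3\delta$ which is a moderate translation.
\end{lemma}

\begin{proof}
Partition $I$ into finitely many intervals of length at most $\ell/2$. One of them, $J'$, lies in the domain of $\tau$. By Lemma~\ref{lem:exceptional}(1) there is $N\ge1$, depending only on $\ell$, such that for $k\ge N$ we have $f^k\circ\tau=f^k$ on $J'$, and \eqref{eq:long} holds for $J'$. If $\nu(\ell)$ is small, then $\rho(x)=\tau(x+v)$ with $0<|v|\le\nu(\ell)$, and $s^k|v|\in[\nu_0/s,\nu_0]$ for some $k\ge N$. Let $L$ be a long lap of $f^k|_{J'}$. On $L\cap(L-v)$ we have $f^k(\rho(x))=f^k(x+v)$, so this interval carries the required piece.
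\end{proof}

Put $\eta_0=\frac13\min\{\nu(\delta),\nu_0/s\}$. A piece of length $2\delta$ is {\em defective} if its restriction to the middle half of its domain is at distance at least $\eta_0$ from every symmetry on that half. A matching sequence is {\em stable} if, for all large $i$, $\psi_i$ has no defective $k$-piece with $1\le k\le n_i$.

Let $\rho$ be the limit of a stable sequence. If $L$ carries a $k$-piece of $\rho$, then each interval in $\Int L$ carries a $k$-piece of $\psi_i$ for large $i$, and these pieces converge to that of $\rho$. So if $n_i\to\infty$, then $\rho$ has no piece as in the conclusion of Lemma~\ref{lem:amplify}. The same holds if $n_i\not\to\infty$, as $\rho$ is then a symmetry. Therefore:
\begin{equation}\label{eq:gap}
\parbox{0.82\textwidth}{\em if $\rho$ is the limit of a stable sequence, and a piece of $\rho$ of length at least $\ell$ is within $\nu(\ell)$ of a symmetry, then it equals that symmetry.}
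\end{equation}

Where there are few folds, this forces a stable sequence to follow its limit down to the scale $s^{-n_i}$.

\begin{lemma}\label{lem:track}
Let $(\psi_i,n_i)$ be a stable sequence on $J$, with limit $\rho$ and $n_i\to\infty$. Suppose that $\rho$ is a symmetry on every interval contained in $(x',x)\subset J$. Let $W$ be $[-r,0]$ or $[-r,r]$. Suppose that, for all large $k$, the interval $W_k=x+s^{-k}W$ lies in $J$, and that each of $f^k$ and $f^k\circ\rho$ has at most three turning points in its interior. Then for every interval $W'\subset\Int W$,
\[
s^{n_i}\sup\{|\psi_i(z)-\rho(z)|: z\in x+s^{-n_i}W'\}\to0 .
\]
\end{lemma}

\begin{proof}
Let $k_0$ be so large that the hypotheses hold for $k\ge k_0$ and $x-rs^{-k_0}>x'$. Fix $e>0$ with $3se<r/(28s)$ and $2se\le\nu(r/20)$. Let $i$ be so large that $28\Lambda\eps_i<e$ and $\psi_i$ has the orientation of $\rho$. Put
\[
z_k=x-rs^{-k}/2,\qquad E_k=s^k|\psi_i(z_k)-\rho(z_k)|.
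\]
Suppose that $k_0\le k\le n_i$ and $E_k\le2se$. The interval $V_k=W_k\cap\psi_i^{-1}(\rho(W_k))$ contains $z_k$, and it splits into at most seven intervals carrying $k$-pieces of $\psi_i$. By \eqref{eq:isom},
\begin{equation}\label{eq:track}
\big|\,s^k|\psi_i-\rho|-E_k\big|\le28\Lambda\eps_i\qquad\text{on }V_k .
\end{equation}
So $V_k$ is all of $W_k$, apart from end segments of length at most $3se\,s^{-k}$. In particular $z_{k+1}\in V_k$, and $E_{k+1}\le s(E_k+e)$.

For large $i$ we have $E_{k_0}\le e$. Assume that for infinitely many $i$ there is a first $k=k_i\in(k_0,n_i]$ with $E_k>e$. Then $E_k\le2se$. Some interval of length $rs^{-k}/7$ in $[x-rs^{-k},x]$ carries a $k$-piece of $\rho$. Its middle half carries a $k$-piece $\tau_i$ of $\rho$, which is a symmetry. By \eqref{eq:track}, it also carries a $k$-piece $\chi_i$ of $\psi_i$, and $|\chi_i-\tau_i|=E_k+o(1)$ uniformly. Along a subsequence, the domains of these pieces contain a common interval of length $r/20$. On it the $\tau_i$ can be taken equal, by Lemma~\ref{lem:exceptional}(1), and $(\chi_i,n_i-k_i)$ can be taken to be a matching sequence. This sequence is stable, and its limit is at a distance between $e$ and $2se$ from a symmetry. This contradicts \eqref{eq:gap}.

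So $E_{n_i}\le e$ for large $i$. As $e$ is arbitrarily small, the lemma follows from \eqref{eq:track}.
\end{proof}

\begin{proposition}\label{prop:recog}
Every matching sequence is stable, and its limit is a symmetry.
\end{proposition}

\begin{proof}
We first show that the limit $\rho:J\to I$ of a stable sequence is a symmetry. We may assume that $n_i\to\infty$. Let $U$ be the union of the interiors, relative to $J$, of the sets $Z_k$. We have to prove that $U=J$.

By \eqref{eq:long}, for large $k$ the turning points of $f^k$ and $f^k\circ\rho$ cut $J$ into at most $4\Lambda s^k|J|$ intervals. So $\rho$ has a $k$-piece of length $4\delta$. By stability, its central part of length $\delta$ is within $2\eta_0$ of a symmetry, and by \eqref{eq:gap} it is a symmetry. Hence $U\ne\emptyset$.

Assume that $U\neq J$. Then some $x\in J\setminus U$ is an endpoint of a component of $U$, say $[x',x)\subset U$. If $x$ is a cusp at some time, then its value $m$ is not precritical, and we put $e_j=\dist(f^j(m),C_f)>0$. We distinguish three cases.

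\medskip
{\bf Case I:} {\em $x$ is a cusp at some time, and $\inf_j e_j>0$.} For small $r$ and all large $k$, neither $f^k$ nor $f^k\circ\rho$ turns in $[x-rs^{-k},x+rs^{-k}]$, except at $x$. On one half of this interval, \eqref{eq:mirror} gives $|f^k(\rho(z))-f^k(z)|=2s^k|z-x|$. But Lemma~\ref{lem:track} and $\eps_i\to0$ imply that $f^{n_i}\circ\rho-f^{n_i}\to0$ uniformly on $x+s^{-n_i}[-r/2,r/2]$. This is a contradiction.

\medskip
{\bf Case II:} {\em $x$ is never a cusp.} Then $x$ lies in no $Z_k$. So Lemma~\ref{lem:ends} applies, and so does Lemma~\ref{lem:track} with $W=[-r,0]$. For $k=n_i$, some subinterval of $x+s^{-k}[-3r/4,-r/4]$ carries a $k$-piece of $\rho$ of length $r/6$. These pieces are symmetries, and by Lemma~\ref{lem:ends} they differ from the identity. By Lemma~\ref{lem:track}, their distance to the identity tends to $0$. This contradicts Lemma~\ref{lem:exceptional}(1).

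\medskip
{\bf Case III:} {\em $x$ is a cusp at some time, and $\inf_j e_j=0$.} We will find a piece of $\rho$ which is a small non-zero translation. Put $\ell=\delta_{1/10}/(2s)$, and fix $\theta\le\frac1{20}$ with $2\theta\le\nu(\ell)$.

By \eqref{eq:mirror}, the reflection in $m$, restricted to a one-sided neighborhood of some length $r_0$, is a piece of $\rho$. Take $j$ large with $e_j<\min\{r_0,e_0,\dots,e_{j-1}\}$. Let $N$ be minimal with $s^{-N}\le e_j$, and put $M=\min\{j,N\}$ and $z=f^{j-M}(m)$. We can make $M$ as large as we wish, and
\begin{equation}\label{eq:close}
\dist(f^M(z),C_f)=e_j<s^{1-M}.
\end{equation}
The reflection in $z$, restricted to a one-sided neighborhood of length $s^{-M}$, is also a piece of $\rho$. Indeed, if $M=j$, then $z=m$ and $s^{-M}\le r_0$. If $M=N$, then $s^{-M}$ is less than $r_0,e_0,\dots,e_{j-1}$, so we can push the reflection forward along the orbit of $m$.

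We apply Lemma~\ref{lem:good} on $[0,2M]$, for both $\theta$ and $\frac1{10}$. It gives $u\in[\frac54M,\frac74M]$ such that $y=s^{-u}$ is $\theta$-good and $\frac1{10}$-good at $z$. Note that $s^{-3M/4}\le s^My\le s^{-M/4}$. By \eqref{eq:close}, $f^{M+1}$ is not monotone on $Y=[z-(1-\theta)y,z+(1-\theta)y]$. The first iterate which is not monotone on $Y$ has a single turning point $\zeta$ there, because the images of $Y$ are still short. We have $\zeta\ne z$ since $z$ is not precritical, and $|\zeta-z|\le\theta y$ since $y$ is $\theta$-good.

Put $v=2(\zeta-z)$, and let $k>M$ be maximal with $s^ky\le\delta_{1/10}$. The symmetry around $\zeta$ gives
\[
f^k(z-w)=f^k(z+w+v)\qquad\text{for } w\in[y/4,3y/4].
\]
Here $|v|\le y/10$, and $f^k$ is monotone on $z\pm[y/10,9y/10]$. Hence the $k$-pieces of the reflection in $z$ carried by $z\pm[y/4,3y/4]$ are translations of size $s^k|v|\in(0,2\theta]$. They have length at least $\ell$, and one of them is a piece of $\rho$. This contradicts \eqref{eq:gap}.

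\medskip
So limits of stable sequences are symmetries. Finally, suppose that a matching sequence is not stable. For infinitely many $i$, let $k_i\le n_i$ be maximal such that $\psi_i$ has a defective $k_i$-piece $\chi_i$. Along a subsequence, there is an interval $D$ which lies in the domains of all the $\chi_i$, contains their middle halves, and on which they converge. By the maximality of $k_i$, the sequence $(\chi_i|_D,n_i-k_i)$ is stable. So it converges to a symmetry on $D$, which is impossible for defective pieces.
\end{proof}

\section{Homeomorphisms of multimodal inverse limits}\label{sec:homeo}

Throughout this section, $h:K_f\to K_g$ is a homeomorphism.

\begin{defi}\label{df:tight}
An arc $A$ is an {\em $n$-arc} if $\pi_n|_A$ is injective. We call $h$ {\em tight} if there are $n_i,m_i\to\infty$ and $n_i$-arcs $A_i\subset K_f$ such that $h(A_i)$ is an $m_i$-arc, and both $|\pi_{n_i}(A_i)|$ and $|\pi_{m_i}(h(A_i))|$ are bounded away from $0$.
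\end{defi}

We first show that tightness leads to commensurability. Afterwards we show that the hypotheses of our theorems force $h$ to be tight. We write $\var$ for the total variation of a function along an arc.

\begin{lemma}\label{lem:length}
There is $c_h>0$ such that, for every $\eta>0$, all sufficiently large $n$ and $m$, and every $n$-arc $A\subset K_f$ with $|\pi_n(A)|\ge\eta$,
\[
t^m\var(\pi_m|_{h(A)})\ge c_h\,s^n|\pi_n(A)| .
\]
\end{lemma}

\begin{proof}
Take $\eps>0$ such that $d(x,x')\ge4\delta$ implies $d(h(x),h(x'))\ge2\eps$. By \eqref{eq:long}, $A$ contains at least $\frac12s^n|\pi_n(A)|$ non-overlapping arcs whose endpoints are at distance at least $4\delta$. For $y,y'\in K_g$ we have $d(y,y')\le2t^m|\pi_m(y)-\pi_m(y')|+2^{-m}$. So if $2^{-m}\le\eps$, then each of these arcs contributes at least $\eps t^{-m}/2$ to the variation.
\end{proof}

A continuous injection $\phi:J\to I$ {\em preserves symmetries} if, for every homeomorphism $\tau$ between subintervals of $J$, $\tau$ is a symmetry of $f$ exactly when $\phi\circ\tau\circ\phi^{-1}$ is a symmetry of $g$.

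\begin{lemma}\label{lem:affine}
If $h$ is tight and $f$ is not exceptional, then $g$ is not exceptional, and there is an affine map $\phi:J\to I$ which preserves symmetries.
\end{lemma}

\begin{proof}
Consider the monotone maps $\phi_i=\pi_{m_i}\circ h\circ(\pi_{n_i}|_{A_i})^{-1}$. By Lemma~\ref{lem:length} for $h$ and $h^{-1}$, the ratios $t^{m_i}/s^{n_i}$ are bounded away from $0$ and $\infty$. Applied to subarcs, the same lemma gives $c>0$ such that, for every $\eta>0$ and all large $i$, the maps $\phi_i^{\pm1}$ multiply the length of each interval longer than $\eta$ by at least $c$. By Helly's selection theorem, a subsequence converges on some interval $J$ to a bi-Lipschitz map $\phi$. By monotonicity the convergence is uniform.

Let $\tau$ be a symmetry of $g$ between intervals in $\Int\phi(J)$, with $g^N\circ\tau=g^N$, and put $\psi_i=\phi_i^{-1}\circ\tau\circ\phi_i$. The two points of $A_i$ above $x$ and $\psi_i(x)$ have $h$-images with the same projection $\pi_{m_i-N}$. By the uniform continuity of $h^{-1}$, we get $f^{n_i}\circ\psi_i-f^{n_i}\to0$ uniformly. By Proposition~\ref{prop:recog}, $\phi^{-1}\circ\tau\circ\phi$ is a symmetry of $f$ on each interval in the interior of its domain. If $g$ were exceptional, then Lemma~\ref{lem:exceptional}(2) would give infinitely many symmetries of $f$ on one interval. So $g$ is not exceptional, and the roles of $f$ and $g$ can be exchanged.

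We now deal with endpoints, say in the direction from $f$ to $g$. Let $\tau:D\to\Int J$ be a symmetry of $f$ with $D\subset\Int J$, and let $x$ be an endpoint of $D$. We claim that $\rho=\phi\circ\tau\circ\phi^{-1}$ is a symmetry up to the point $y=\phi(x)$. This is clear if $\tau$ extends past $x$ as a symmetry. Otherwise $x$ is a cusp of the extended isometry, so $x$ or $\tau(x)$ is precritical. Replacing $\tau$ by its inverse if necessary, we may assume that the reflection $R$ in $x$ is a symmetry near $x$. The maps $\phi_i\circ R\circ\phi_i^{-1}$ then form a matching sequence for $g$ near $y$. By Proposition~\ref{prop:recog} it is stable, and its limit, the reflection in $y$, is a symmetry.

Suppose that the claim fails, and say that $y$ is the right endpoint of $\phi(D)$. By Lemma~\ref{lem:ends}, for large $k$ the map $g^k$ has at most one turning point in $(y-rt^{-k},y)$. Hence it has at most three in $(y-rt^{-k},y+rt^{-k})$. So Lemma~\ref{lem:track} applies to the decreasing maps $\phi_i\circ R\circ\phi_i^{-1}$. It shows that their fixed points satisfy $|\phi_i(x)-y|=o(t^{-m_i})$. By the remark after Definition~\ref{df:matching}, the maps $\phi_i\circ\tau\circ\phi_i^{-1}$ now give a matching sequence on an interval $[y',y]$. By Proposition~\ref{prop:recog}, $\rho$ is a symmetry there after all. This proves the claim. After shrinking $J$, we conclude that $\phi$ preserves symmetries.

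It remains to see that $\phi$ is affine. Let $x\in\Int J$ be a point of differentiability, and put $\mu=|\phi'(x)|$. By Lemma~\ref{lem:good} there are arbitrarily small $y$ which are $\frac14$-good at $x$. Put $L=x+[y/4,3y/4]$, and let $k$ be maximal with $s^ky\le\delta_{1/4}$. There is $N$, independent of $y$, such that $f^{k+N}(L)=I$, and $f^{k+N}|_L$ has no more laps than $f^N$. By Lemma~\ref{lem:laps}(1), any interval $J'\subset J$ therefore splits into $O(s^k)=O(1/y)$ intervals $V$, each of which is mapped into $L$ by a symmetry $\tau$. For each of them,
\[
|\phi(V)|=|\phi(\tau(V))|=\mu|V|+o(y),
\]
uniformly in $V$. Summing and letting $y\to0$ gives $|\phi(J')|=\mu|J'|$.
\end{proof}

\begin{proposition}\label{prop:tight}
If $h$ is tight and $f$ is not exceptional, then $f$ and $g$ are commensurable.
\end{proposition}

\begin{proof}
Let $\phi:J\to I$ be as in Lemma~\ref{lem:affine}, with slope $\pm\mu$. We first note:
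\begin{equation}\label{eq:factor}
\parbox{0.82\textwidth}{\em if $f^k(J)=I$, then for all large $l$ there is a continuous map $\alpha:I\to I$ with $g^l\circ\phi=\alpha\circ f^k$ on $J$.}
\end{equation}
Indeed, consider the maps $g^l\circ\phi\circ(f^k|_L)^{-1}$, for the laps $L$ of $f^k|_J$. Since $\phi$ preserves symmetries, for large $l$ any two of them agree if their domains overlap in an interval. If two domains meet in a single point, then this point is interior to a third domain by Lemma~\ref{lem:laps}(4), so the two maps agree there as well. This proves \eqref{eq:factor}. The same statement holds for $\phi^{-1}$.

Write $x\sim_fx'$ if $f^n(x)=f^n(x')$ for some $n$. Every class meets every interval, and $f$ induces a bijection $\bar f$ of $I/{\sim_f}$. By \eqref{eq:factor} and its counterpart, $\phi$ induces a bijection $\Phi:I/{\sim_f}\to I/{\sim_g}$.

For large $k$, choose $l=l(k)$ with $1\le\mu t^l/s^k<t$. The turning points of $f^k$ and $g^l\circ\phi$ cut $J$ into $O(s^k)$ intervals. Let $L_k$ be the longest one, and put
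\[
\phi^{(k)}=g^l\circ\phi\circ(f^k|_{L_k})^{-1}.
\]
These maps are affine with absolute slope at least $1$, and they preserve symmetries. Their domains have length bounded below, so infinitely many of them contain a common interval $J^*$. Fix two symmetric intervals in $J^*$ with different midpoints. By Lemma~\ref{lem:exceptional}(1) for $g$, there are only finitely many possibilities for the images of these midpoints under $\phi^{(k)}$. Hence $\phi^{(k)}=\phi^{(k')}$ on $J^*$ for some $k<k'$. Put $a=k'-k$ and $b=l(k')-l(k)$. Comparing slopes gives $s^a=t^b$, so $b\ge1$. Passing to classes gives
\[
\Phi\circ\bar f^{\,a}=\bar g^{\,b}\circ\Phi .
\]

Now take $k_0$, $l_0$ and $\alpha_0$ as in \eqref{eq:factor}, with $g^{l_0}(\phi(J))=I$. The map $\alpha_0$ induces $\bar g^{\,l_0}\circ\Phi\circ\bar f^{-k_0}$, so $\alpha_0(f^a(x))\sim_g g^b(\alpha_0(x))$ for all $x\in I$. By Baire's theorem, there is an interval $V$ on which
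\[
g^j\circ\alpha_0\circ f^a=g^{j+b}\circ\alpha_0
\]
for all large $j$. Let $f^N(V)=I$. By \eqref{eq:factor} with $k=k_0+N$, for large $j$ there is a continuous surjection $\alpha$ with $g^j\circ\alpha_0=\alpha\circ f^N$. Then $\alpha\circ f^a=g^b\circ\alpha$ on $f^N(V)=I$.

On $J$ we have $\alpha\circ f^{k_0+N}=g^{l_0+j}\circ\phi$. By the counterpart of \eqref{eq:factor}, for large $M$ there is a continuous $\beta$ with $f^{k_0+N+aM}=\beta\circ g^{l_0+j}\circ\phi$ on $J$. Hence $\beta\circ\alpha=f^{aM}$. Finally, $\alpha\circ\beta\circ\alpha=g^{bM}\circ\alpha$, so $\alpha\circ\beta=g^{bM}$.
\end{proof}

To prove tightness we use that a small subcontinuum is built from a single arc by successive unfoldings. For unimodal maps this structure goes back to \cite{BB}; see \cite{AC} for the absence of small zigzags in the multimodal case. Let $\kappa$ be given by Lemma~\ref{lem:laps}(2) for $g$, with $\eta$ the length of the shortest lap of $g$.

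\begin{lemma}\label{lem:unfold}
Let $B\subset K_g$ be a continuum with $0<|\pi_m(B)|\le\kappa$, and let $y\in B$. Then there are an $m$-arc $B^m\subset B$ with $\pi_m(B^m)=\pi_m(B)$, and points $y^j\in B$, $j\ge m$, such that:
\begin{enumerate}
\item $y^m\in B^m$, $y^j\to y$, and $\pi_m(y^j)=\pi_m(y)$ for all $j$;
\item either $y^j=y^{j+1}$, or these points are the endpoints of an arc in $B$ which has an orientation reversing homeomorphism preserving $\pi_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The continuum $B$ is the inverse limit of the intervals $\pi_j(B)$. For $j\ge m$, each of them contains at most one turning point. So $g:\pi_{j+1}(B)\to\pi_j(B)$ has a continuous right inverse $\iota_j$. Put
\[
B^j=\{z\in B:\pi_{i+1}(z)=\iota_i(\pi_i(z))\text{ for all } i\ge j\}.
\]
This is a $j$-arc with $\pi_j(B^j)=\pi_j(B)$, and $B^j\subset B^{j+1}$. Let $y^j$ be the point of $B^j$ with $\pi_j(y^j)=\pi_j(y)$. Then (1) holds. The points $\pi_{j+1}(y^j)$ and $\pi_{j+1}(y^{j+1})$ have the same image under $g$. If they are different, then the reflection in the turning point between them lifts to $B^{j+1}$ and gives (2).
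\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:exceptional}(2), $f$ is not exceptional. By Proposition~\ref{prop:tight} it suffices to show that $h$ is tight.

Let $p$ be an asymmetric periodic point. The map $f$ is monotone on small one-sided neighborhoods of $p$, so it sends an asymmetric side of $p$ to an asymmetric side of $f(p)$. Replacing $f$ by an iterate changes neither its symmetries, nor its inverse limit, nor the conclusion. So we may assume that $p$ is fixed together with an asymmetric side, say the right one. Thus there is $r>0$ such that
\[
f(p+u)=p+su \quad\text{and}\quad [p,p+u]\text{ is not symmetric},\qquad 0<u\le r .
\]
Define a continuous injection $\gamma:[0,\infty)\to K_f$ by $\pi_n(\gamma(u))=p+s^{-n}u$ whenever $u\le rs^n$. Its image is dense, because $f$ is locally eventually onto.

\medskip
{\em Claim. There is $\eps\in(0,r/2)$ such that no interval $[u,v]$ with $0\le u\le\eps$ and $v\ge r$ has a decreasing self-homeomorphism $\chi$ with $d(\gamma\circ\chi,\gamma)\le\eps$.}

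\medskip
Otherwise take $[u_i,v_i]$ and $\chi_i$ for a sequence $\eps_i\to0$. Let $n_i\ge0$ be minimal with $v_i\le rs^{n_i}$, and assume that $s^{-n_i}v_i\to v\in[r/s,r]$. The maps
\[
\psi_i(p+s^{-n_i}w)=p+s^{-n_i}\chi_i(w)
\]
satisfy $|f^{n_i}\circ\psi_i-f^{n_i}|\le\eps_i$, and their domains start within $\eps_is^{-n_i}$ of $p$. So a subsequence gives a matching sequence on $[p,p+v/2]$. Its limit is the reflection which sends $p$ to $p+v$. By Proposition~\ref{prop:recog}, the interval $[p,p+v]$ is symmetric. This contradiction proves the claim.

Let $m$ be so large that points of $K_g$ with the same projection $\pi_m$ have $h$-preimages within $\eps$ of each other. Since $h\circ\gamma$ has dense image, there is $T$ such that the arc $B=h(\gamma([0,T]))$ has $|\pi_m(B)|=\kappa$. Apply Lemma~\ref{lem:unfold} with $y=h(\gamma(0))$, and write $y^j=h(\gamma(u_j))$ with $u_j\in[0,T]$. Then $u_j\to0$.

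Suppose that $u_{j+1}\le\eps$, where $j\ge m$. By Lemma~\ref{lem:unfold}(2) and the claim, $u_j<r$. Since $\pi_m(y^j)=\pi_m(y)$, it follows that
\[
u_j=|\pi_0(\gamma(u_j))-\pi_0(\gamma(0))|\le\eps .
\]
By downward induction, $u_m\le\eps$. Therefore $A=h^{-1}(B^m)$ has the form $\gamma([u,v])$ with $u\le\eps$.

As $m\to\infty$, the arcs $B^m$ become dense in $K_g$, because $\pi_{m-N}(B^m)=I$ for a fixed $N$. Hence $v\to\infty$. Let $n$ be minimal with $v\le rs^n$. Then $n\to\infty$, and $A$ is an $n$-arc with
\[
|\pi_n(A)|=s^{-n}(v-u)\ge r/(2s).
\]
Its image $B^m$ is an $m$-arc with $|\pi_m(B^m)|=\kappa$. So $h$ is tight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonrec}]
If $K_f$ is not a Knaster continuum, then $f$ is not exceptional, and again it suffices to show that $h$ is tight.

Let $Q$ be the union of $C_f$ and the periodic orbits which meet $C_f$. Take $\eta>0$ less than all distances between distinct points of $Q$, and less than $\inf_{j\ge1}|f^j(c)-c|$ for each non-periodic $c\in C_f$. Let $\kappa'$ be given by Lemma~\ref{lem:laps}(2) for $f$ and this $\eta$.

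If $|f^n(J)|\le\kappa'$, then each $c\in C_f$ is interior to at most one of the intervals $f^j(J)$, $j\le n$. This is clear if $c$ is not periodic. If $c$ is periodic and interior to $f^j(J)$, then by induction each later interval has a point of the orbit of $c$ as an endpoint, and has no turning point in its interior. Consequently, if $A\subset K_f$ is an arc with $|\pi_n(A)|\le\kappa'$, then $f$ is monotone on all but at most $\#C_f$ of the intervals $\pi_j(A)$, $j>n$, and has two laps on the others. So $A$ splits into at most $D=2^{\#C_f}$ $n$-arcs.

By Lemma~\ref{lem:unfold}, $K_g$ contains a $0$-arc $B_0$ with $|\pi_0(B_0)|<1$. Then $B_m=\sigma_g^m(B_0)$ is an $m$-arc with $\pi_m(B_m)=\pi_0(B_0)$. Put $A=h^{-1}(B_m)$. Since $A\ne K_f$ and $f$ is locally eventually onto, $|\pi_n(A)|\to0$ as $n\to\infty$. Let $n$ be minimal with $|\pi_n(A)|\le\kappa'$. As $m\to\infty$, the arcs $B_m$ become dense, so $n\to\infty$ and $|\pi_n(A)|\ge\kappa'/s$. Thus $A$ contains an $n$-arc $A'$ with $|\pi_n(A')|\ge\kappa'/(sD)$.

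We have $\var(\pi_n|_A)\le D$. So Lemma~\ref{lem:length}, applied to $h^{-1}$ and $B_m$, shows that $s^n/t^m$ is bounded below. Applied to $h$ and $A'$, it then shows that the $m$-arc $h(A')$ has $|\pi_m(h(A'))|$ bounded below. Hence $h$ is tight.
\end{proof}

\end{document}
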